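\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Finite time blow-up for the defocusing fourth-order Schr\"odinger equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every sufficiently high dimension the defocusing equation $iu_t+\Delta^2u+|u|^2u=0$ has solutions with smooth compactly supported data which blow up in finite time. The same holds for every odd power, above a dimension independent of the power, and in the presence of second-order dispersion. The solutions are asymptotically self-similar. We construct their profiles by letting the dimension tend to infinity. In this limit the nonlinearity becomes a Dirichlet condition, and each zero of the Airy function produces a profile.
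\end{abstract}

\section{Introduction}
We study the formation of singularities in the Cauchy problem for the defocusing fourth-order Schr\"odinger equation
\begin{equation}\label{Eq}
\begin{cases}
i\partial_tu+\Delta^2u+\mu\Delta u+|u|^{p-1}u=0\quad\text{in }[0,T)\times\R^n,\\
u|_{t=0}=u_0,
\end{cases}
\end{equation}
where $p\geq3$ is an odd integer and $\mu\in\R$. The main example is the cubic equation with $\mu=0$. Smooth solutions conserve the mass $\int|u|^2dx$ and the energy
\[
\int_{\R^n}\Big(\frac12|\Delta u|^2-\frac\mu2|\nabla u|^2+\frac1{p+1}|u|^{p+1}\Big)dx,
\]
so they remain bounded in $H^2$. The critical regularity is $s_c=\frac n2-\frac4{p-1}$, and the problem is energy supercritical when $s_c>2$. For the cubic equation this means $n\geq9$.

Equation \eqref{Eq} comes from the work of Karpman \cite{Ka} and Karpman and Shagalov \cite{KS} on higher-order dispersion in Kerr media. Its subcritical theory was examined by Fibich, Ilan and Papanicolaou \cite{FIP}, and the linear dispersive estimates are due to Ben-Artzi, Koch and Saut \cite{BKS}. For the cubic equation with $\mu=0$, Pausader \cite{P09} proved global well-posedness in $H^2$ for $n\leq8$ and scattering for $5\leq n\leq8$. Miao, Wu and Zhang \cite{MWZ} carried both results below the energy space for $5\leq n\leq7$. Other energy-critical cases were treated in \cite{P07,MXZ}.

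Much less is known in the supercritical range. The cubic equation is ill-posed in $H^2$ for $n\geq9$ \cite{P09}, but this does not decide whether smooth solutions stay smooth. Miao and Zheng \cite{MZ} showed, for $\mu=0$ and $n\geq9$, that a solution is global and scatters provided that it is bounded in $\dot H^{s_c}$. Blow-up is known for the focusing sign, see Boulenger and Lenzmann \cite{BL}. To our knowledge, no singular solution of the defocusing problem \eqref{Eq} with smooth localized data has been found, for any $n$ or $p$.

We show that global regularity fails in all high dimensions.

\begin{theorem}\label{the1}
There is an integer $n_0$ with the following property. Let $n\geq n_0$, let $p\geq3$ be odd and let $\mu\in\R$. Then there are a radial $u_0\in C_c^\infty(\R^n)$ and $T<\infty$ such that the solution of \eqref{Eq} belongs to $C([0,T);H^k(\R^n))$ for every $k$, and
\begin{equation}\label{asym}
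u(t,x)=(T-t)^{-\frac1{p-1}-ib}\,\big(P+R(t)\big)\Big(\frac{x}{(T-t)^{1/4}}\Big),\qquad \lim_{t\to T}\|R(t)\|_{L^\infty}=0 .
\end{equation}
Here $b>0$, and $P\neq0$ is smooth and tends to zero at infinity. In particular, $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$. Moreover
\begin{equation}\label{log}
\|u(t)\|_{\dot H^{s_c}}\lesssim1+|\log(T-t)|^{1/2}.
\end{equation}
\end{theorem}

The main step is the construction of the profile $P$.

\begin{theorem}\label{the2}
Let $-a<0$ be a zero of the Airy function $\Ai$, and let $\kappa>0$. For $n\geq n_0(a,\kappa)$ and every odd $p\geq3$, there is $b>0$ with
$|2^{13/3}\sqrt3\,a\,b\,n^{-5/3}-1|<\kappa$
for which
\begin{equation}\label{Peq}
\Delta^2P+i\Big(\frac14x\cdot\nabla+\frac1{p-1}\Big)P-bP+|P|^{p-1}P=0
\end{equation}
has a nonzero smooth radial solution on $\R^n$. This solution tends to zero at infinity and belongs to $\dot H^s$ for all $s\geq\frac n2-\frac2{p-1}$.
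\end{theorem}

\begin{remark}
Each of these profiles occurs in \eqref{asym}. By \eqref{log}, the a priori bound assumed in \cite{MZ} cannot be removed, or even weakened to logarithmic growth. Our proof uses compactness and gives no numerical value for $n_0$. Supercritical dimensions below $n_0$ are not treated.
\end{remark}

The closest earlier results concern the second-order equation. Tao \cite{Tao} obtained blow-up for certain defocusing systems. For the scalar equation, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} built blow-up solutions from implosions of the compressible Euler equations, for four pairs $(n,p)$. Non-radial solutions were then found in \cite{CGSS}. Self-similar blow-up was obtained recently by Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} for three pairs $(n,p)$, by interval arithmetic, and in the preprint \cite{OA} on $\mathbb T^{12}$ for a large power, by certified rational computations. As in \cite{OA}, our profile has a nonlinear core and an almost linear exterior, which are joined by a topological argument. Our large parameter, however, is the dimension. This allows the cubic power and requires no machine computation.

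Here is the idea. The linear part of \eqref{Peq} has a turning point on a sphere, near which radial solutions have the form $r^{-(n-1)/2}v(y)$. The variable $y$ resolves a layer of relative width $n^{-2/3}$, and $v$ nearly solves the Airy equation $-v''=(y+i\eta)v$, with $\eta$ proportional to $n^{5/3}/b$. Across this layer the factor $r^{-(n-1)/2}$ changes by $e^{cn^{1/3}}$. The nonlinear potential is therefore negligible to the right of some point $y_0$, and it forces $v$ to vanish to the left of that point. The regularity of $P$ at infinity selects the solution $\Ai(e^{i\pi/3}(y+i\eta))$, so we need
\[
y_0+i\eta=ae^{2\pi i/3}.
\]
This is the classical relation between Airy zeros and the resonances of a convex obstacle \cite{Ol,SZ}. It gives $\eta>0$, which is the sign that blow-up requires. It also gives $y_0<0$, so the whole core lies in a region where only the positivity of the potential is needed. We never have to describe the profile in the core. An Airy turning point also appears, in a different role, in the focusing profiles of Bahri, Martel and Rapha\"el \cite{BMR}.

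To pass from the profile to localized data, we prove stability of finite codimension in a homogeneous Sobolev space above $s_c$. This strategy is known; see in particular Li \cite{Li}, and also \cite{MRRS,BCGS}.

Section 2 contains the linear estimates and the local theory. In Section 3 we compute the resolvent in the limit of large dimension. Theorem \ref{the2} is proved in Section 4, and Theorem \ref{the1} in Section 5.

We end with the notation. Put
\[
F(z)=|z|^{p-1}z,\qquad\alpha=\frac4{p-1}\in(0,2],\qquad s_c=\frac n2-\alpha,\qquad\sigma=\frac{n-\alpha}2 .
\]
A parameter $\zeta=y_0+i\eta$ ranges over a fixed compact subset $\Omega$ of $\{y_0<0<\eta\}$, and
\begin{equation}\label{par}
\nu=\frac n2-1,\qquad h=\frac1\nu,\qquad\delta=\Big(\frac{h^2}2\Big)^{1/3},\qquad\omega=\frac{4\delta\eta}{s_c}.
\end{equation}
Thus $\delta\sim n^{-2/3}$, $\omega\sim n^{-5/3}$ and $\nu\delta\sim n^2\omega\sim n^{1/3}$. We shall also fix a radius $L\geq10$. The constants $C,c>0$ depend only on $\Omega$, and in particular not on $n$, $p$ or $L$. Constants $C_L$ may also depend on $L$. The dimension is always large in terms of $\Omega$ and $L$, and limits as $n\to\infty$ are uniform in $p$ and $\zeta$. The constants hidden in $\lesssim$ may depend on $n$ and $p$.

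All functions on $\R^n$ are radial. We write $r=|x|=1+\delta y$ and
\[
\langle f,g\rangle=\int_0^\infty f\bar g\,r^{n-1}dr,\qquad\|f\|=\langle f,f\rangle^{1/2},\qquad f^\sharp=r^{(n-1)/2}f .
\]
The radial Fourier transform is normalized as
\[
\tilde f(\rho)=\int_0^\infty f\,e_\rho\,r^{n-1}dr,\qquad f=\int_0^\infty\tilde f(\rho)e_\rho\,\frac{d\rho}\rho,\qquad e_\rho(r)=\nu\rho\,r^{-\nu}J_\nu(\nu\rho r).
\]
It is unitary onto $L^2(d\rho/\rho)$. It sends $-h^2\Delta$ to $\rho^2$ and $x\cdot\nabla+\frac n2$ to $-\rho\partial_\rho$. On $\dot H^s$ we use the norm $\|f\|_s=\|\rho^s\tilde f\|_{L^2(d\rho/\rho)}$, and we regard $\dot H^\sigma$ as a subspace of $L^{2n/\alpha}$. For $s\geq\sigma$ and $N\geq1$ we also set
\[
\|f\|_{s,N}=\|m\tilde f\|_{L^2(d\rho/\rho)},\qquad m(\rho)=\rho^\sigma\min(\rho,N)^{s-\sigma}.
\]

\section{The Linear Estimates and Local Well-Posedness}
We use the following facts about Bessel functions \cite[10.14.4, 10.9.6, 10.19(iii)]{DLMF}:
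\begin{align}
&|J_\nu(\nu z)|\leq(e|z|/2)^\nu e^{\nu|\Im z|}\leq e^{2\nu|z|}\quad\text{for all }z,\label{B1}\\
&|J_\nu(\nu z)|\leq2e^{\nu|\Im z|}\quad\text{for }|\arg z|<\pi/2,\label{B2}\\
&(\nu/2)^{1/3}J_\nu(\nu)\to\Ai(0),\qquad(\nu/2)^{2/3}J_\nu'(\nu)\to-\Ai'(0)\quad\text{as }\nu\to\infty.\label{B3}
\end{align}
Under the substitution
\begin{equation}\label{PQ}
b=\frac1{4\omega},\qquad T=bh^4,\qquad P(x)=h^{-\alpha}T^{\frac\alpha4+ib}Q(T^{1/4}x),
\end{equation}
equation \eqref{Peq} becomes
\begin{equation}\label{Qeq}
\cL Q+F(Q)=0,\qquad\cL=h^4\Delta^2-1+i\omega(x\cdot\nabla+\alpha).
\end{equation}
We have $\cL=H-i\omega s_c$ with $H$ symmetric, and we put $\cL^*=H+i\omega s_c$. Let
\[
\phi(z)=\frac{e^{4z}-1}4-z,\qquad E_\pm(\rho)=\rho^{\pm s_c}e^{-i\phi(\log\rho)/\omega}.
\]
For $\rho>0$ we have $1/E_-=\overline{E_+}$ and
\begin{equation}\label{conj}
\widetilde{\cL f}=-i\omega E_-\,\rho\partial_\rho(\tilde f/E_-),\qquad\widetilde{\cL^*f}=-i\omega E_+\,\rho\partial_\rho(\tilde f/E_+).
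\end{equation}
The group $S(\tau)=e^{i\tau\cL/\omega}$ is therefore given by
\begin{equation}\label{S}
\widetilde{S(\tau)f}(\rho)=\frac{E_-(\rho)}{E_-(e^\tau\rho)}\tilde f(e^\tau\rho),\qquad\text{so that}\quad\|S(\tau)f\|_s=e^{-(s-s_c)\tau}\|f\|_s .
\end{equation}
The operator $\cL$ has one inverse below the critical regularity and a different one above it.

\begin{lemma}[Two resolvents]\label{res}
{\rm(i)} Let $V$ be real and bounded, and let $g\in L^2$. Then $(\cL+V)w=g$ has exactly one distributional solution $w=(\cL+V)^{-1}g$ in $L^2$, and $\|w\|\leq C\delta^{-1}\|g\|$.

{\rm(ii)} Let $g\in\dot H^\sigma$. Then $\cL w=g$ has exactly one solution in $\dot H^\sigma$, namely $\cR g=\frac1{i\omega}\int_0^\infty S(\tau)g\,d\tau$, and $\|\cR g\|_{s,N}\leq\frac2{\alpha\omega}\|g\|_{s,N}$.
\end{lemma}
\begin{proof}
By \eqref{conj}, $H$ is unitarily equivalent to $-i\omega\rho\partial_\rho$. The Schwartz functions with $\tilde f\in C_c^\infty(0,\infty)$ form a core, so $H$ and $H+V$ are essentially self-adjoint on $C_c^\infty$. Since $\omega s_c=4\delta\eta$, this proves (i).

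For $\tau\geq0$, \eqref{S} gives $\|S(\tau)g\|_{s,N}\leq e^{-\alpha\tau/2}\|g\|_{s,N}$. This proves the existence and the bound in (ii). A solution of $\cL w=0$ has $\tilde w=\mathrm{const}\cdot E_-$, and $\rho^\sigma E_-\notin L^2(d\rho/\rho)$. This proves uniqueness.
\end{proof}

We need two standard inequalities with constants at most exponential in the dimension.

\begin{lemma}\label{sob}
For $f\in\dot H^\sigma$ we have
\begin{align}
|f(r)|&\leq C^np^{1/2}r^{-\alpha/2}\|f\|_\sigma,\label{point}\\
\|F(f)\|_{s,N}&\leq p\,(2p)^s\big(3^{n/2}\|f\|_{L^\infty}\big)^{p-1}\|f\|_{s,N}.\label{tame}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{B1} and \eqref{B2}, $\int_0^\infty\rho^{-2\sigma}|e_\rho(1)|^2d\rho/\rho\leq C^n/\alpha$. The Cauchy--Schwarz inequality gives \eqref{point} at $r=1$, and scaling gives the general case.

For \eqref{tame}, let $B_K=\{\xi\in\R^n:h|\xi|\leq K\}$. Let $f_K$ be the de la Vall\'ee Poussin mean of $f$, whose Fourier multiplier is $|B_{K/2}|^{-1}1_{B_{3K/2}}*1_{B_{K/2}}$. This multiplier takes values in $[0,1]$, equals $1$ on $B_K$, and vanishes outside $B_{2K}$. By Cauchy--Schwarz and Plancherel, its kernel has $L^1$ norm at most $(|B_{3K/2}|/|B_{K/2}|)^{1/2}=3^{n/2}$.

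Since $F$ is a polynomial of degree $p$ in $z$ and $\bar z$, the spectrum of $F(f_K)$ lies in $B_{2pK}$. Writing $\Theta_f(K)=\|1_{\rho>K}\tilde f\|_{L^2(d\rho/\rho)}$, we get
\[
\Theta_{F(f)}(2pK)\leq\|F(f)-F(f_K)\|\leq p\big(3^{n/2}\|f\|_{L^\infty}\big)^{p-1}\Theta_f(K).
\]
Now square, integrate against $d(m(K)^2)$, and use $m(2pK)\leq(2p)^sm(K)$.
\end{proof}

In the radial variable we have $(-h^2\Delta f)^\sharp=Af^\sharp$ and $(\cL f)^\sharp=\cL^\sharp f^\sharp$, where
\[
A=-h^2\partial_r^2+\frac{1-h^2/4}{r^2},\qquad\cL^\sharp=A^2-1+i\omega\Big(r\partial_r+\frac12-s_c\Big).
\]
Since $\omega/h\sim\delta$, it follows that
\begin{equation}\label{coef}
\cL^\sharp=(h\partial_r)^4+\sum_{j=0}^3c_j(r)(h\partial_r)^j,\qquad|c_j(r)|\leq C(1+\delta|r|)\quad(r\in\C,\ |r|\geq\tfrac12),
\end{equation}
with $c_j$ holomorphic. In the variable $y$ we have $A=1+2\delta(-\partial_y^2-y)+O(\delta^2)$. As $\omega/\delta^2\to0$, we obtain
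\begin{equation}\label{airyop}
(4\delta)^{-1}\cL^\sharp=-\partial_y^2-y-i\eta+o(1)\qquad(n\to\infty).
\end{equation}
Here $o(1)$ is an operator of order four in $\partial_y$ whose coefficients tend to zero in $C^\infty_{\rm loc}(\R)$. The same formula holds for $\cL^*$, with $+i\eta$ in place of $-i\eta$.

\begin{lemma}\label{ode}
For $r\geq1$ and $I_r=[r,r+h/r]$,
\[
\sum_{j=0}^3(h/r)^j|\partial_r^jv(r)|\leq C(r/h)^{1/2}\big(\|v\|_{L^2(I_r)}+\|\cL^\sharp v\|_{L^2(I_r)}\big).
\]
\end{lemma}
\begin{proof}
Rescale $I_r$ to $[0,1]$. By \eqref{coef}, $r^{-4}\cL^\sharp$ becomes $\partial^4$ plus terms of lower order with coefficients bounded by $C$. These terms are absorbed by interpolation, and $H^4(0,1)\subset C^3[0,1]$.
\end{proof}

We also use a simple form of the local smoothing effect \cite{CS}.

\begin{lemma}[Local smoothing]\label{smooth}
Let $I$ be a bounded interval, and let $g(t)$ be supported in a fixed ball. Then, uniformly for $|\mu|\leq1$,
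\[
\Big\|\int_Ie^{it(\Delta^2+\mu\Delta)}g(t)\,dt\Big\|_{H^{2n+1}}\lesssim\|g\|_{L^2(I;H^{2n})}.
\]
\end{lemma}
\begin{proof}
After commuting with $\Delta^n$, it suffices to bound the $\dot H^1$ norm of the part $\rho\geq1$ by $\|g\|_{L^2(I;L^2)}$. Put $\check g(\lambda)=\int_Ie^{it\lambda}g(t)dt$ and $\lambda(\rho)=(\nu\rho)^4-\mu(\nu\rho)^2$. The transform of the integral is $\langle\check g(\lambda(\rho)),e_\rho\rangle$, which is $\lesssim\rho\|\check g(\lambda(\rho))\|$ by \eqref{B2}. Since $\lambda'(\rho)\gtrsim\rho^3$ for $\rho\geq1$, the claim follows from Plancherel's theorem in $t$.
\end{proof}

Finally, let $X=\dot H^\sigma\cap\dot H^{2n}$, with norm $\|f\|_\sigma+\|f\|_{2n}$. It embeds in the continuous functions vanishing at infinity, and $C_c^\infty$ is dense in it. By the product rule \cite[Chapter 2]{BCD} it is an algebra.

\begin{proposition}[Local well-posedness]\label{lwp}
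For $u_0\in X$, problem \eqref{Eq} has a unique maximal solution $u\in C([0,T);X)$. If $u_0\in H^k$ with $k\geq2n$, then $u\in C([0,T);H^k)$.
\end{proposition}
\begin{proof}
The linear flow is isometric on the algebras $X$ and $H^k$, so the contraction principle applies in both. The $H^k$ solution continues as long as the $X$ solution does, by Gronwall's inequality and $\|F(u)\|_{H^k}\lesssim\|u\|_{L^\infty}^{p-1}\|u\|_{H^k}$.
\end{proof}

\section{The Resolvent in Large Dimension}
The two resolvents of Lemma \ref{res} differ by an operator of rank one, which we now compute.

\begin{proposition}\label{Phi}
There are smooth radial functions $\Phi_\pm$ on $\R^n$, depending continuously on $\zeta$ in $C^\infty_{\rm loc}$, such that $\cL\Phi_-=0$, $\cL^*\Phi_+=0$, and the following hold.

{\rm(i)} For every compactly supported $g\in\dot H^\sigma$,
\begin{equation}\label{rank}
\cR g=\cL^{-1}g-\frac{i\pi}{2\delta^2}\langle g,\Phi_+\rangle\,\Phi_- .
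\end{equation}

{\rm(ii)} As $n\to\infty$, $\Phi_\pm^\sharp(1+\delta y)-\Ai(-y\pm i\eta)\to0$ in $C^\infty_{\rm loc}(\R)$.

{\rm(iii)} We have $|\Phi_\pm(r)|\leq C_Lr^{-3\nu/4}$ for $1\leq r\leq L+1$, and $|\Phi_-(r)|\leq2^nL^{-\nu}$ for $r\geq L$.
\end{proposition}
\begin{proof}
{\bf Step 1: Definition and proof of (i).} Let $\Gamma$ be the contour $z=s-i\vartheta$, where $\vartheta=\min(s,\frac1{10})$ and $s\in\R$. For $s\leq0$ we have $\Im\phi(z)\leq-|s|(1-e^{4s})$. For $s\geq0$, the inequality $\sin4\vartheta\geq4\vartheta e^{-2\vartheta}$ gives $\Im\phi(z)\leq-\vartheta(e^{4s-2\vartheta}-1)$. Hence, on $\Gamma$,
\begin{equation}\label{Gam}
\Im\phi(z)\leq-c|\phi(z)|,\qquad|\phi(z)|\geq\begin{cases}c|z|^2,&|z|\leq1,\\c(|z|+|e^z|),&|z|\geq1.\end{cases}
\end{equation}
Define
\begin{equation}\label{Psi}
\Psi_\pm(r)=\nu r^{-\nu}\int_\Gamma e^{(1\pm s_c)z-i\phi(z)/\omega}J_\nu(\nu re^z)\,dz .
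\end{equation}
This is $\int E_\pm(\rho)e_\rho(r)\,d\rho/\rho$ with $\rho=e^z$. By \eqref{B1}, the integrand, including the prefactor, is
\[
\lesssim\exp\Big(\big(\tfrac n2\pm s_c\big)\Re z+\nu|\Im(re^z)|+\omega^{-1}\Im\phi(z)\Big).
\]
So $\Psi_\pm$ is an entire function of $r^2$, and it is continuous in $\zeta$.

This bound also shows how the contour may be moved. Since $\frac n2\pm s_c>0$, its left end may be replaced by any ray on which $\Re z\to-\infty$ and $\Im z\geq-1$. In the strip $-\frac15\leq\Im z\leq0$ we have $\Im\phi(z)\leq-c|\Im z|e^{4\Re z}$ for large $\Re z$. The right end may therefore be moved to any horizontal line in this strip below the real axis. For $\Psi_-$ it may be moved onto the real axis, by \eqref{B2} and $s_c>1$. The same is true for $\Psi_+$ after pairing with a test function, by the Paley--Wiener theorem. Thus
\[
\langle g,\Psi_\pm\rangle=\int_0^\infty\tilde g\,\overline{E_\pm}\,\frac{d\rho}\rho\qquad(g\in C_c^\infty).
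\]
As $\tilde g=O(\rho^{n/2})$ near zero, \eqref{conj} gives $\cL\Psi_-=\cL^*\Psi_+=0$. It also gives
\[
\widetilde{\cR g}(\rho)=\frac{E_-(\rho)}{i\omega}\int_\rho^\infty\tilde g\,\overline{E_+}\,\frac{d\rho'}{\rho'},\qquad
\widetilde{\cL^{-1}g}(\rho)=-\frac{E_-(\rho)}{i\omega}\int_0^\rho\tilde g\,\overline{E_+}\,\frac{d\rho'}{\rho'} .
\]
Hence $\cR g-\cL^{-1}g=(i\omega)^{-1}\langle g,\Psi_+\rangle\Psi_-$. We set
\[
\Phi_\pm=\beta^{-1}\Psi_\pm,\qquad\beta=e^{-i\pi/4-i\omega s_c^2/8}\,\delta^{-1}(\pi\omega/2)^{1/2}.
\]
Then \eqref{rank} holds for test functions, and by mollification it holds as stated.

{\bf Step 2: Proof of (ii).} Let $\lambda_\pm=1\mp i\omega s_c$ and $z_\pm=\frac14\log\lambda_\pm=\mp i\delta\eta+O(\delta^2)$. A direct computation gives $E_\pm(e^{z_\pm+z})=E_\pm(e^{z_\pm})e^{-i\lambda_\pm\phi(z)/\omega}$ and
\[
E_\pm(e^{z_\pm})=\exp\Big(\frac i{4\omega}(\lambda_\pm\log\lambda_\pm-\lambda_\pm+1)\Big)=\exp\Big(-\frac{i\omega s_c^2}8+O(\delta^3/\omega)\Big).
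\]
Note that $\delta^3/\omega\to0$. Translating the contour by $z_\pm$, we get
\begin{equation}\label{saddle}
r^\nu\Phi_\pm(r)=(1+o(1))\frac{e^{i\pi/4}}{(\pi\omega/2)^{1/2}}\int_\Gamma e^{-i\lambda_\pm\phi(z)/\omega}\;\nu\delta J_\nu(\nu re^{z_\pm+z})\,e^z\,dz .
\end{equation}
Since $\lambda_\pm\to1$, \eqref{Gam} gives $|e^{-i\lambda_\pm\phi/\omega}|\leq e^{-c|\phi|/\omega}$ on $\Gamma$. By \eqref{B1} and $n\omega\to0$, the part $|z|\geq1$ contributes $O(e^{-c/\omega})$ for $|r|\leq L+1$.

To treat the rest, put $\mathcal J(\xi)=\nu\delta J_\nu(\nu e^{\delta\xi})$, and note that $\nu\delta=(\nu/2)^{1/3}$. Bessel's equation reads
\[
\mathcal J''=\frac{1-e^{2\delta\xi}}{2\delta}\,\mathcal J .
\]
By \eqref{B3}, $\mathcal J(\xi)\to\Ai(-\xi)$ locally uniformly in $\C$. Gronwall's inequality gives $|\mathcal J(\xi)|\leq Ce^{C|\xi|^{3/2}}$ for $|\delta\xi|\leq2$.

In \eqref{saddle}, take $r=1+\delta y$ with $y$ in a compact subset of $\C$, and put $z=\omega^{1/2}z'$. The argument of $\mathcal J$ is then $y\mp i\eta+o(1)+\omega^{1/2}\delta^{-1}z'$, and $\omega^{1/2}\delta^{-1}\to0$. Moreover $\phi(z)=2z^2+O(z^3)$ and
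\[
\int_{(1-i)\R}e^{-2iz'^2}dz'=e^{-i\pi/4}(\pi/2)^{1/2}.
\]
Dominated convergence gives the limit in (ii) locally uniformly in $y\in\C$. Cauchy's estimates give the convergence of the derivatives.

{\bf Step 3: Proof of (iii).} Let $1\leq r\leq L+1$. For $z\in\Gamma$ with $|z|\leq1$, \eqref{B2} bounds the Bessel function in \eqref{saddle} by $2e^{C_Ln(\delta+|z|)}$. Integrating against $e^{-c|z|^2/\omega}$, we find
\[
r^\nu|\Phi_\pm(r)|\leq e^{C_L(n\delta+n^2\omega)}\leq e^{C_Ln^{1/3}} .
\]
The right side is at most $r^{\nu/4}$ once $y$ exceeds a constant depending on $L$. For the remaining $y\geq0$ we use (ii). This proves the first bound.

For $r\geq L$, take $z=\log(L/r)+z'$ in \eqref{Psi}, where $z'$ runs over the two rays $(-1+i)s$ and $s$, $s\geq0$. We extract the factor
\[
r^{-\nu}(L/r)^{1-s_c}=L^{-\nu}(L/r)^\alpha\leq L^{-\nu}.
\]
The real ray contributes at most $2\int_0^\infty e^{(1-s_c)s}ds\leq2$. On the other ray we have $\Im\phi(z)\leq-s(1-e^{-4s})$. There we also have $|J_\nu(\nu Le^{z'})|\leq2e^{2\nu Ls}$, by \eqref{B2} for $s\leq1$ and by \eqref{B1} for $s\geq1$. Hence
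\[
|\Psi_-(r)|\leq C\nu L^{-\nu}\Big(1+\int_0^\infty e^{C_Lns-c\min(s,s^2)/\omega}ds\Big)\leq e^{C_Ln^{1/3}}L^{-\nu}.
\]
Since $|\beta|\sim n^{-1/6}$, the second bound follows.
\end{proof}

From now on we define $\cR g$ by \eqref{rank} for every compactly supported $g\in L^2$. By (i), $\cR$ is then a well-defined linear right inverse of $\cL$ on $L^2_{\rm comp}+\dot H^\sigma$. Since $\cL^*\Phi_+=0$,
\begin{equation}\label{left}
\cR\cL v=v\qquad\text{for all compactly supported }v\in H^4 .
\end{equation}

\section{Construction of the Profile}
We recall some facts about the Airy function \cite[\S\S9.2, 9.7, 9.9]{DLMF}. Put
\[
\cA(\xi)=\Ai(-\xi),\qquad\cA_\pm(\xi)=e^{\pm i\pi/3}\Ai(e^{\pm i\pi/3}\xi).
\]
These functions solve $-v''=\xi v$, and they satisfy
\begin{equation}\label{airy}
\cA=\cA_++\cA_-,\qquad\cA'\cA_--\cA\cA_-'=\frac1{2\pi i},\qquad|\cA_\pm(y+i\eta)|\sim y^{-\frac14}e^{\pm\eta\sqrt y}\quad(y\to+\infty).
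\end{equation}
The zeros of $\Ai$ are negative and simple. Therefore
\[
D_\infty(\zeta)=-\cA_+(\zeta)/\cA_-(\zeta)
\]
is holomorphic for $\Im\zeta>0$, and it has a simple zero at $\zeta_*=ae^{2\pi i/3}$. We take for $\Omega$ any closed disc centred at $\zeta_*$ which lies in $\{y_0<0<\eta\}$ and is so small that
\begin{equation}\label{disc}
\Re\frac{D_\infty(\zeta)}{D_\infty'(\zeta_*)(\zeta-\zeta_*)}\geq\frac12\qquad\text{on }\partial\Omega .
\end{equation}

\begin{proposition}\label{prof}
For all large $n$ and all odd $p\geq3$, there are $\zeta\in\Omega$ and a nonzero solution $Q$ of \eqref{Qeq} on $0<r<\infty$ which agrees for large $r$ with an element of $\dot H^\sigma$.
\end{proposition}
\begin{proof}
We look for $Q=\varepsilon U$, where
\[
\varepsilon=e^{\nu\delta y_0}\leq e^{-cn^{1/3}} .
\]
The nonlinearity will be treated as a potential for $r<1$ and as a source for $r\geq1$.

Let $\chi$ be a fixed smooth function of $y$ with values in $[0,1]$, equal to $0$ for $y\leq0$ and to $1$ for $y\geq1$. Let $\psi$ be a smooth function of $r$ with values in $[0,1]$, equal to $0$ for $r\leq L$ and to $1$ for $r\geq L+1$, such that
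\begin{equation}\label{psi}
|(h\partial_r)^j\psi|\leq C^j\qquad(0\leq j\leq2n).
\end{equation}
This is an Ehrenpreis cutoff, obtained by convolving $1_{r\geq L+1/2}$ with $2n$ mollifiers of width $1/(8n)$.

Fix a truncation level $M\geq1$. No constant $C$ or $C_L$ below depends on $M$. Let $\mathcal K$ be the set of triples $(\zeta,V,f)$ such that $\zeta\in\Omega$, $0\leq V\leq M1_{r<1}$, $f=0$ for $r<1$, and
\begin{itemize}
\item[(a)] $|f(r)|\leq n^{-10}r^{-2\nu}$ for $1\leq r\leq L+1$;
\item[(b)] $f^\sharp$ extends from $(L-3,L+3)$ to a holomorphic function on $\mathbb D=\{r\in\C:|r-L|<3\}$ which is bounded by $1$;
\item[(c)] $\psi^pf\in\dot H^\sigma$ and $\|\psi^pf\|_\sigma\leq L^{-\nu p/2}$.
\end{itemize}
This is a nonempty closed bounded convex subset of $\C\times L^2\times L^{2n/\alpha}$. It is therefore compact and metrizable in the weak topology. We choose $L$ so large that
\begin{equation}\label{Lch}
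C^{np}\leq L^{\nu p/6}
\end{equation}
for each of the finitely many constants $C$ which appear in this form below. This choice is independent of $n$ and $p$.

{\bf Step 1: The linear problem.} Let $(\zeta,V,f)\in\mathcal K$ and $Z=-\cR f$. Split $f=f_1+\psi^pf$. By (a) and Proposition \ref{Phi}(iii), we have $\|f_1\|\leq n^{-10}$ and $|\langle f_1,\Phi_+\rangle|\leq C_Ln^{-10}$. We estimate $\cR f_1$ by \eqref{rank} and Lemmas \ref{res}(i) and \ref{ode}. We estimate $\cR(\psi^pf)$ by (c), Lemma \ref{res}(ii), \eqref{point} and \eqref{Lch}. The result is
\begin{equation}\label{Z}
|Z(r)|\leq n^{-8}\big(r^{-\nu}+|\Phi_-(r)|\big)+L^{-\nu}\qquad(r\geq1).
\end{equation}
In particular, $Z^\sharp=O(n^{-8})$ on bounded sets of $y\geq0$. By Lemma \ref{ode}, the same holds for $(h\partial_r)^jZ^\sharp$ with $j\leq3$.

The function $g_0=-(1-\chi)f-[\cL,\chi](\Phi_-+Z)$ is supported in $0\leq y\leq1$. By the preceding bounds, \eqref{airyop} and Proposition \ref{Phi}(ii), it satisfies $|g_0^\sharp|\leq C\delta$. Define
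\[
w=(\cL+V)^{-1}g_0,\qquad U=\chi(\Phi_-+Z)+w .
\]
Since $V\chi=0$, we have
\begin{equation}\label{U}
(\cL+V)U=-f,\qquad\|g_0\|\leq C\delta^{3/2},\qquad\|w\|\leq C\delta^{1/2}.
\end{equation}
The function $U-\Phi_--Z$ lies in $L^2$, and $\cL$ maps it to $-VU$. So it equals $-\cL^{-1}(VU)$, and \eqref{rank} gives
\begin{equation}\label{G}
G:=-\cR(VU+f)=U-D\Phi_-,\qquad D:=1-\frac{i\pi}{2\delta^2}\langle VU,\Phi_+\rangle .
\end{equation}
Our aim is to achieve $D=0$. Pairing the equation in \eqref{U} with $(1-\chi)\Phi_+$, we obtain
\begin{equation}\label{D}
D=1+\frac{i\pi}{2\delta^2}\big\langle U,\cL^*((1-\chi)\Phi_+)\big\rangle+O(n^{-8}).
\end{equation}
Here $\cL^*((1-\chi)\Phi_+)$ is supported in $0\leq y\leq1$ and has norm at most $C\delta^{3/2}$. Hence $|D|\leq C$.

Let $\Pi$ be the nearest point projection of $\C$ onto $\Omega$. We define a map $(\zeta,V,f)\mapsto(\hat\zeta,\hat V,\hat f)$ by
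\begin{equation}\label{map}
\hat\zeta=\Pi\Big(\zeta-\frac D{D_\infty'(\zeta_*)}\Big),\qquad\hat V=1_{r<1}\min\big(|\varepsilon U|^{p-1},M\big),\qquad\hat f=1_{r\geq1}\,\varepsilon^{p-1}F(G).
\end{equation}

{\bf Step 2: The map preserves $\mathcal K$.} By \eqref{U} and Lemma \ref{ode}, $|w(r)|\leq C(\delta/h)^{1/2}r^{-\nu}$ for $r\geq1$. Since $G=(\chi-D)\Phi_-+\chi Z+w$, Proposition \ref{Phi}(iii) and \eqref{Z} give
\begin{equation}\label{Gb}
|G(r)|\leq n\,r^{-3\nu/4}\quad(1\leq r\leq L+1),\qquad|G(r)|\leq3^nL^{-\nu}\quad(r\geq L).
\end{equation}
Thus $|\hat f|\leq n(\varepsilon n)^{p-1}r^{-9\nu/4}$ on $[1,L+1]$, and $\hat f$ satisfies (a).

For $r>1$ we have $\cL^\sharp G^\sharp=-f^\sharp$. By \eqref{coef} and (b), this is a first-order system for $((h\partial_r)^jG^\sharp)_{j\leq3}$ whose coefficients and source are holomorphic and bounded by $C/h$ on $\mathbb D$. Its data at $r=L$ are at most $C^n$, by \eqref{Gb} and Lemma \ref{ode}. So $G^\sharp$ extends holomorphically to $\mathbb D$, and Gronwall's inequality gives $|G^\sharp|\leq C^n$ there. Consequently $\hat f^\sharp$ has the extension
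\[
\varepsilon^{p-1}r^{-\frac{(p-1)(n-1)}2}\,G^\sharp(r)^{\frac{p+1}2}\,\overline{G^\sharp(\bar r)}^{\,\frac{p-1}2},
\]
whose modulus is at most $C^{np}L^{-\nu(p-1)}\leq1$. This is (b).

To prove (c), write
\[
\cL(\psi G)=g-\psi^pf,\qquad g=[\cL,\psi]G+(\psi^p-\psi)f .
\]
The function $g$ is smooth and supported in $[L,L+1]$. We apply Cauchy's estimates to $G^\sharp$, $f^\sharp$ and the $c_j$, and use \eqref{psi} together with $j!\,h^j\leq C^n$ for $j\leq2n$. The Leibniz rule then gives $[g^\sharp]_n\leq C^{np}$, where
\[
[v]_k=\max_{j\leq k}\ \sup_{[L,L+1]}|(h\partial_r)^jv| .
\]
For $k\leq n$ we have $kh\leq3$, and so
\[
[r^{-2}v]_k\leq L^{-2}\sum_{l\geq0}(l+1)(kh/L)^l\,[v]_k\leq[v]_k .
\]
Hence $[Av]_{k-2}\leq2[v]_k$. By iteration,
\[
\|g\|_\sigma\leq\|g^\sharp\|_{L^2(dr)}+\|A^{\lfloor n/2\rfloor}g^\sharp\|_{L^2(dr)}\leq C^{np}.
\]
Now $G=\cR\cL G$ by definition. Also $G\in H^4_{\rm loc}$ by elliptic regularity, so \eqref{left} applies to $(1-\psi)G$. Therefore $\psi G=\cR(g-\psi^pf)$, and Lemma \ref{res}(ii) yields
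\begin{equation}\label{Gs}
\psi G\in\dot H^\sigma,\qquad\|\psi G\|_\sigma\leq C^{np}.
\end{equation}
Finally, $\psi^p\hat f=\varepsilon^{p-1}F(\psi G)$. By \eqref{tame}, \eqref{Gb}, \eqref{Gs} and \eqref{Lch},
\[
\|\psi^p\hat f\|_\sigma\leq C^{np}L^{-\nu(p-1)}\leq C^{np}L^{-2\nu p/3}\leq L^{-\nu p/2}.
\]
This is (c).

{\bf Step 3: Existence of a fixed point.} Keep $n,p,M$ fixed, and let $(\zeta_k,V_k,f_k)$ converge weakly to $(\zeta,V,f)$ in $\mathcal K$. The corresponding functions $\cL^{-1}f_1$ and $w$ are bounded in $L^2$, and the functions $\cR(\psi^pf)$ are bounded in $\dot H^\sigma$. By interior elliptic estimates, all of them are bounded in $H^4_{\rm loc}(\R^n)$. Along a subsequence they converge in $H^3_{\rm loc}$, so we can pass to the limit in their equations. The uniqueness statements in Lemma \ref{res} identify the limits.

It follows that $D_k\to D$, and that $U_k\to U$ and $G_k\to G$ pointwise for $r>0$. The images under \eqref{map} are bounded and converge pointwise, hence weakly. So the map is weakly continuous, and it has a fixed point by the Schauder--Tychonoff theorem.

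{\bf Step 4: An energy estimate.} Let $\theta$ be a fixed smooth cutoff in $y$, equal to $1$ for $y\leq2$ and to $0$ for $y\geq3$. Put $v=\theta w\in H^4$. Then
\[
\Re\langle(\cL+V)v,v\rangle=\Re\langle g_0,\theta v\rangle+\tfrac12\big\langle[\theta,[H,\theta]]w,w\big\rangle .
\]
Acting on $w^\sharp$, the double commutator is an operator of order two in $h\partial_r$. Its coefficients are supported in $2\leq y\leq3$ and are $O(h^2/\delta^2)=O(\delta)$. Squaring and integrating the estimate of Lemma \ref{ode}, we see that $(h\partial_r)^jw^\sharp$, $j\leq3$, has $L^2(dr)$ norm at most $C\delta^{1/2}$ on this set. So the right side is at most $C\delta^2$.

On the left side we use $\rho^4-1\geq2(\rho^2-1)$, and the fact that $r\leq1+3\delta$ on the support of $v$. This gives
\[
\|h^2\Delta v\|^2-\|v\|^2\geq2\int_0^\infty\Big(|h\partial_rv^\sharp|^2+\Big(\frac{1-h^2/4}{r^2}-1\Big)|v^\sharp|^2\Big)dr\geq2\int_0^\infty|h\partial_rv^\sharp|^2dr-C\delta^2 .
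\]
Since $\omega/h\sim\delta$, the first-order term contributes at most $\int|h\partial_rv^\sharp|^2dr+C\delta^3$ in modulus. Passing to the variable $y$ and recalling that $h^2=2\delta^3$, we obtain
\begin{equation}\label{en}
\int|w^\sharp|^2dy+\int_{y\leq2}|\partial_yw^\sharp|^2dy\leq C,\qquad\int V|w^\sharp|^2dy\leq C\delta .
\end{equation}

{\bf Step 5: The limit $n\to\infty$.} Put
\[
U_\zeta(y)=\cA(y+i\eta)-\frac{\cA(\zeta)}{\cA_-(\zeta)}\cA_-(y+i\eta).
\]
We claim that at every fixed point, uniformly in $p$ and $M$,
\begin{equation}\label{lim}
D=D_\infty(\zeta)+o(1),\qquad\sup_{0\leq y\leq1}|U^\sharp-U_\zeta|=o(1).
\end{equation}
Take any sequence of fixed points with $n\to\infty$ and with arbitrary $p$ and $M$. It is enough to prove \eqref{lim} along a subsequence. We may assume that the parameters converge, and we write $\zeta=y_0+i\eta$ for their limit.

By \eqref{en}, we may also assume that $w^\sharp$ converges to some $w_\infty\in L^2(\R)$, weakly in $L^2_{\rm loc}$ and locally uniformly for $y\leq2$. Then $U^\sharp$ converges in the same sense to $U_\infty=\chi\,\cA(\cdot+i\eta)+w_\infty$. On bounded sets of $y$,
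\[
|\varepsilon U|=e^{-\nu\delta(y-y_0+o(1))}|U^\sharp|,\qquad\nu\delta\sim n^{1/3}.
\]
Suppose that $U_\infty(y_1)\neq0$ for some $y_1<y_0$. Then eventually $V=\hat V\geq1$ on a fixed neighbourhood of $y_1$, where $U=w$. This contradicts the second bound in \eqref{en}. By continuity, $U_\infty(y_0)=0$.

On compact subsets of $(y_0,\infty)$, the potential $V=\hat V$ is exponentially small in $n^{1/3}$, so $V=o(\delta)$. Also $f^\sharp=o(\delta)$ there. Hence \eqref{airyop} and \eqref{U} give
\[
-U_\infty''=(y+i\eta)U_\infty\qquad(y>y_0).
\]
Since $U_\infty-\cA(\cdot+i\eta)\in L^2(y_0,\infty)$, \eqref{airy} shows that this difference is a multiple of $\cA_-(\cdot+i\eta)$. The condition at $y_0$ then gives $U_\infty=U_\zeta$ on $[y_0,\infty)$.

We now pass to the limit in \eqref{D}, using $dr=\delta\,dy$ and $\overline{\Phi_+^\sharp}\to\cA(\cdot+i\eta)$. After two integrations by parts,
\begin{align*}
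\lim D&=1+2\pi i\int_{y_0}^\infty U_\zeta\,(-\partial_y^2-y-i\eta)\big[(1-\chi)\cA(y+i\eta)\big]dy\\
&=1-2\pi i\,U_\zeta'(y_0)\cA(\zeta)=1-\frac{\cA(\zeta)}{\cA_-(\zeta)}=D_\infty(\zeta).
\end{align*}
The last two equalities use \eqref{airy}. This proves \eqref{lim}.

{\bf Step 6: Conclusion.} Fix $n$ large. Suppose that $D\neq0$ at a fixed point. Then $\hat\zeta=\zeta$ forces $\zeta\in\partial\Omega$, and it forces $-D/D_\infty'(\zeta_*)$ to be a positive multiple of $\zeta-\zeta_*$. This contradicts \eqref{disc} and \eqref{lim}. Therefore $D=0$ and $G=U$.

Thus $Q_M=\varepsilon U$ solves \eqref{Qeq}, except that $|Q_M|^{p-1}$ is replaced by $\min(|Q_M|^{p-1},M)$ for $r<1$. Let $M\to\infty$ with $n$ and $p$ fixed. By \eqref{en} and \eqref{Gb}, the functions $Q_M$ are uniformly bounded on compact subsets of $(0,\infty)$. The truncation is eventually inactive on each such set, and the equation bounds the derivatives there.

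Along a subsequence, $\zeta$ converges and $Q_M$ converges locally uniformly to a solution $Q$ of \eqref{Qeq} on $(0,\infty)$. It is nonzero by \eqref{lim}, because $\sup_{[0,1]}|U_\zeta|\geq c$ on $\Omega$. Finally, $\psi Q\in\dot H^\sigma$ by \eqref{Gs}.
\end{proof}

So far we have no pointwise information at the origin. There is no maximum principle, so we use a Lyapunov function in Emden--Fowler variables, as Gazzola and Grunau \cite{GG} did for the focusing elliptic problem.

\begin{lemma}[Removable singularity]\label{rem}
Let $n>4+2\alpha$. Every radial solution of \eqref{Qeq} on $\R^n\setminus\{0\}$ extends to a smooth solution on $\R^n$.
\end{lemma}
\begin{proof}
The function $q(t)=e^{\alpha t}Q(e^t)$ satisfies
\begin{equation}\label{EF}
h^4\mathcal P(\partial_t)q+F(q)=e^{4t}(q-i\omega q').
\end{equation}
Here $\mathcal P(\lambda)=\lambda^4+k_3\lambda^3+k_2\lambda^2+k_1\lambda+k_0$ has the roots $\alpha$, $\alpha+2$, $\alpha+4-n$ and $\alpha+2-n$. Thus $k_0>0$, $k_3=2(n-4-2\alpha)>0$, and
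\[
k_1=-k_0\Big(\frac1\alpha+\frac1{\alpha+2}-\frac1{n-4-\alpha}-\frac1{n-2-\alpha}\Big)<0 .
\]

Let $0\leq\varphi\leq1$ be any translate, supported in $t\leq0$, of a fixed bump function. Multiply \eqref{EF} by $\varphi^8\bar q$, integrate by parts, and take real parts. We use
\[
\int\varphi^6|q'|^2\leq\epsilon\int\varphi^8|q''|^2+C_\epsilon\int\varphi^4|q|^2
\]
to absorb the terms of lower order. The result is
\[
\int\varphi^8\big(|q''|^2+|q|^{p+1}\big)dt\lesssim\int\varphi^4|q|^2dt .
\]
As $p+1\geq4$, Young's inequality bounds both sides independently of the translate. So $q$ is bounded as $t\to-\infty$, and by \eqref{EF} so are all its derivatives.

Next multiply \eqref{EF} by $\bar q'$ and take real parts. The terms of even order and the nonlinear term are exact derivatives, and $\Re(q'''\bar q')=(\Re\, q''\bar q')'-|q''|^2$. Hence $k_3|q''|^2-k_1|q'|^2$ is the derivative of a bounded function, up to an error $O(e^{4t})$. It follows that $q'\in L^2(-\infty,0)$, and so $q^{(j)}\to0$ as $t\to-\infty$ for all $j\geq1$. Then \eqref{EF} gives $h^4k_0q+F(q)\to0$, which means that $q\to0$.

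We may now regard \eqref{EF} as a linear equation whose coefficients converge to those of $h^4\mathcal P(\partial_t)$. The polynomial $\mathcal P$ has no root on the imaginary axis, and its smallest positive root is $\alpha$. By the roughness of exponential dichotomies \cite[Lecture 4]{Co}, bounded solutions of such an equation are $O(e^{(\alpha-\epsilon)t})$ for every $\epsilon>0$, together with their derivatives of order at most three.

Thus $\partial_r^jQ=O(r^{-j-\epsilon})$ for $j\leq3$. Since $n>4$, $Q$ solves \eqref{Qeq} across the origin in the sense of distributions. It also lies in $L^k_{\rm loc}$ for every finite $k$. Elliptic regularity shows that it is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the2}]
Proposition \ref{prof} and Lemma \ref{rem} give a nonzero smooth solution $Q\in\dot H^\sigma$ of \eqref{Qeq}. It tends to zero at infinity by \eqref{point}.

Let $s\geq\sigma$. Multiply $Q$ by a smooth cutoff which vanishes on a large ball and equals $1$ near infinity, and call the product $Q_0$. Then $g=\cL Q_0+F(Q_0)$ is a test function, and $Q_0=\cR(g-F(Q_0))$. If the ball is large enough, $\|Q_0\|_{L^\infty}$ is so small that Lemma \ref{res}(ii) and \eqref{tame} give
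\[
\|Q_0\|_{s,N}\leq\frac2{\alpha\omega}\|g\|_s+\frac12\|Q_0\|_{s,N}\qquad\text{for all }N .
\]
These norms are finite. Letting $N\to\infty$, we obtain $Q\in\dot H^s$.

Define $P$ and $b$ by \eqref{PQ}. Then $b=s_c/(16\delta\eta)$ and $\delta=(2^{1/3}+o(1))n^{-2/3}$. By shrinking $\Omega$ we make $\eta$ as close to $\sqrt3a/2$ as we wish. This gives the stated estimate for $b$.
\end{proof}

\section{Proof of Main Theorem}
Fix $n\geq n_0(a,1)$, where $-a$ is any zero of $\Ai$. Fix also $p$, and let $Q$, $\omega$, $b$, $T$ be as above. The scaling $u\mapsto\lambda^\alpha u(\lambda^4t,\lambda x)$ changes $\mu$ to $\lambda^2\mu$, and it preserves the form of \eqref{asym} up to a constant phase. We may therefore assume that $|\mu|$ is as small as we wish.

In the variables
\begin{equation}\label{sim}
u(t,x)=h^{-\alpha}e^{(\alpha+i/\omega)\tau}W(\tau,e^\tau x),\qquad t=T(1-e^{-4\tau}),
\end{equation}
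equation \eqref{Eq} becomes
\begin{equation}\label{Weq}
i\omega\partial_\tau W+\cL W+\mu h^4e^{-2\tau}\Delta W+F(W)=0 .
\end{equation}
Its linear propagator is
\begin{equation}\label{Smu}
S_\mu(\tau,\tau-s)f=e^{-(\alpha+i/\omega)s}\,e^{iT(e^{4s}-1)(\Delta^2+\mu e^{-2\tau}\Delta)}\big[f(e^{-s}\,\cdot)\big].
\end{equation}
This is $S(s)$ followed by a Fourier multiplier of modulus one. For $s\geq0$, its norm on $X$ is at most $e^{-\alpha s/2}$. For $0<\gamma<\alpha/2$, let $Y$ be the space of $v\in C([0,\infty);X)$ with $\|v\|_Y=\sup_\tau e^{\gamma\tau}\|v(\tau)\|_X<\infty$. The operator
\[
\cG_\mu g(\tau)=\frac i\omega\int_0^\tau S_\mu(\tau,\tau')g(\tau')\,d\tau'
\]
is bounded on $Y$, uniformly in $\mu$.

We regard $X$ as a real Banach space. Let $Bv=q_1v+q_2\bar v$ be the derivative of $F$ at $Q$, so that $q_1,q_2\in X$. Let $S_Q(\tau)$ be the group generated by $\frac i\omega(\cL+B)$.

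\begin{lemma}\label{cpt}
The operator $S_Q(1)-S(1)$ is compact on $X$. Moreover $\|(\cG_\mu-\cG_0)B\|_{Y\to Y}\to0$ as $\mu\to0$.
\end{lemma}
\begin{proof}
We have $S_Q(1)-S(1)=\frac i\omega\int_0^1S(1-\tau)BS_Q(\tau)d\tau$. In this formula and in the second assertion, we may approximate $B$ in norm and assume that $q_1,q_2\in C_c^\infty$. Then $B$ maps the unit ball of $X$ to a bounded subset of $H^{2n}$ with fixed support. This set is relatively compact in $L^2$.

Hence the integrals above lie in a compact subset of $L^2$. By \eqref{Smu} and Lemma \ref{smooth}, they are also bounded in $H^{2n+1}$. They therefore form a relatively compact subset of $H^{2n}\subset X$.

For the second assertion, let $\|v\|_Y\leq1$ and consider $e^{\gamma\tau}(\cG_\mu-\cG_0)Bv(\tau)$. The times $\tau'\leq\tau-\ell$ contribute $O(e^{-(\alpha/2-\gamma)\ell})$ in $X$. The remaining times contribute $O_\ell(|\mu|)$ in $L^2$ by \eqref{Smu}, and $O_\ell(1)$ in $H^{2n+1}$ by Lemma \ref{smooth}. We interpolate, let $\mu\to0$, and then let $\ell\to\infty$.
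\end{proof}

{\bf Step 1: The linearized equation.} By Lemma \ref{cpt}, the spectrum of the complexification of $S_Q(1)$ in $\{|z|>e^{-\alpha/2}\}$ consists of isolated eigenvalues of finite multiplicity. Choose $\gamma\in(0,\alpha/2)$ so that none of them has modulus $e^{-\gamma}$. The Riesz projections $\Pi_s,\Pi_u$ give an invariant splitting $X=X_s\oplus X_u$ with $\dim X_u<\infty$. For some $\epsilon>0$ and all $\tau\geq0$,
\[
\|S_Q(\tau)\Pi_s\|\lesssim e^{-(\gamma+\epsilon)\tau},\qquad\|S_Q(-\tau)\Pi_u\|\lesssim e^{(\gamma-\epsilon)\tau}.
\]
Given $k\in Y$, put $g=\frac i\omega Bk$ and
\[
d(\tau)=\int_0^\tau S_Q(\tau-\tau')\Pi_sg(\tau')\,d\tau'-\int_\tau^\infty S_Q(\tau-\tau')\Pi_ug(\tau')\,d\tau' .
\]
Set $v=k+d$ and $\xi=d(0)\in X_u$. Then $k\mapsto(v,\xi)$ is a bounded linear map from $Y$ to $Y\times X_u$, and Duhamel's formula gives
\begin{equation}\label{lin}
v-\cG_0Bv-S(\cdot)\xi=k .
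\end{equation}

{\bf Step 2: The nonlinear equation.} By density, choose $Q_1\in C_c^\infty$ close to $Q$ in $X$. Choose also a linear map $\iota:X_u\to C_c^\infty$ close to the inclusion $X_u\subset X$. We seek a solution $W=Q+v$ of \eqref{Weq} with $v\in Y$ and $W(0)=Q_1+\iota\xi$. In view of \eqref{Qeq}, this is the same as solving \eqref{lin} with
\begin{align*}
k=k(v,\xi)={}&S_\mu(\cdot,0)(Q_1-Q+\iota\xi-\xi)+\big(S_\mu(\cdot,0)-S(\cdot)\big)\xi+(\cG_\mu-\cG_0)Bv\\
&+\cG_\mu\big[F(Q+v)-F(Q)-Bv+\mu h^4e^{-2\tau}\Delta Q\big].
\end{align*}
Here $\Delta Q\in X$ by Theorem \ref{the2}. As $\mu\to0$, the second term tends to zero in $Y$ for each $\xi$, and hence in operator norm on $X_u$. The third term is controlled by Lemma \ref{cpt}. The nonlinear remainder is at least quadratic in $v$, and $X$ is an algebra.

So if $Q_1-Q$, $\iota-\mathrm{id}$ and $\mu$ are small, then $k(0,0)$ is small, and $k$ has a small Lipschitz constant on a fixed small ball of $Y\times X_u$. Its composition with the map of Step 1 is a contraction of that ball. The fixed point gives a global solution of \eqref{Weq} with
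\[
W(0)\in C_c^\infty,\qquad\|W(\tau)-Q\|_X\lesssim e^{-\gamma\tau}.
\]
By \eqref{sim} and Proposition \ref{lwp}, $u$ solves \eqref{Eq} and lies in $C([0,T);H^k)$ for all $k$. Since $X\subset L^\infty$, \eqref{PQ} and \eqref{sim} give \eqref{asym}.

{\bf Step 3: The critical norm.} We use the product law $\dot H^{s_1}\cdot\dot H^{s_2}\subset\dot H^{s_1+s_2-n/2}$, valid for $s_1,s_2<n/2$ and $s_1+s_2>0$ \cite[Chapter 2]{BCD}. Apply it twice to $F(W)=W\cdot\bar W\cdot|W|^{p-3}W$, whose three factors are bounded in $X$. This shows that $F(W(\tau))$ is bounded in $\dot H^{s_c-\alpha/2}$. It is also bounded in $\dot H^\sigma=\dot H^{s_c+\alpha/2}$.

By \eqref{S} and Duhamel's formula, the $L^2(d\rho/\rho)$ norm of $\rho^{s_c}\tilde W(\tau)$ on $e^j\leq\rho\leq e^{j+1}$ is
\[
\lesssim e^{-\frac\alpha2|j+\tau|}+\int_0^\tau e^{-\frac\alpha2|j+s|}\,ds\lesssim e^{-\frac\alpha2\operatorname{dist}(j,[-\tau,0])}.
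\]
Summing the squares over $j\in\mathbb Z$ gives $\|W(\tau)\|_{s_c}^2\lesssim1+\tau$. The $\dot H^{s_c}$ norm is invariant under scaling, so \eqref{log} follows. Theorem \ref{the1} is proved. \qed

\begin{remark}
Step 2 applies to every $Q_1$ in a neighbourhood of $Q$ in $X$, and the correction $\iota\xi$ always lies in the same finite-dimensional space of test functions. In this sense the blow-up is stable with finite codimension among radial data.
\end{remark}

\end{document}
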